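\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{\sc Theorem}
\newtheorem{propo}[subsubsection]{\sc Proposition}
\newtheorem{lema}[subsubsection]{\sc Lemma}
\newtheorem{defe}[subsubsection]{\sc Definition}
\theoremstyle{remark}
\newtheorem{rema}[subsubsection]{\it Remark}
\numberwithin{equation}{section}
\newcommand{\bc}{{\mathbb C}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\wt}{\widetilde}
\newcommand{\Bun}{{\sf Bun}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\bth}{{\boldsymbol\theta}}

\begin{document}

\title[Parahoric torsors for semisimple groups]{Moduli of parahoric torsors for semisimple groups and their birational type}
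\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex curve of genus $g\geq 2$. For a simply connected group $G$, Balaji and Seshadri showed that the semistable parahoric torsors on $X$ form a normal projective variety, homeomorphic to a space of unitary representations. We extend their theorem to all semisimple groups and add birational conclusions to it. The components of the moduli space are always unirational, but they need not be stably rational. For $SO_3$, $SO_4$, $PGL_{4k+2}$ and $PSp_{4k+2}$, on a very general curve of genus at least $5$, no component is stably rational, whatever the weights. This includes the moduli spaces of ordinary principal bundles. For larger groups there are examples on every curve.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve over $\bc$ of genus $g\geq2$, with a set $\cR=\{x_1,\dots,x_m\}$ of marked points, which may be empty. Let $G$ be a connected semisimple group with maximal torus $T$. Write $G=\wt G/\mu$ with $\wt G$ simply connected, and let $K_G=K_{\wt G}/\mu$ be a maximal compact subgroup. A tuple of {\em weights} $\bth=\{\theta_i\}$, with $\theta_i\in Y(T)\otimes\bq$, determines a parahoric Bruhat--Tits group scheme $\cg$ on $X$. It has connected fibres and equals $G$ outside $\cR$.

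Let $\tau_i$ be the conjugacy class of $\exp(2\pi\sqrt{-1}\,\theta_i)$ in $K_{\wt G}$, and $n_i$ the order of its elements. Let $\pi$ be the Fuchsian group with generators $A_j,B_j,C_i$ and relations
\[
\prod_{j=1}^g[A_j,B_j]\prod_{i=1}^mC_i=1,\qquad C_i^{n_i}=1 .
\]

\begin{defe}
A {\em marked homomorphism} of type $\btau=\{\tau_i\}$ is a homomorphism $\rho:\pi\to K_G$ together with a lift of each $\rho(C_i)$ to an element of $\tau_i$. The space of these is denoted by $R^\btau(\pi,K_G)$.
\end{defe}

For $\mu=1$ the lifts carry no information. In that case Balaji and Seshadri \cite{BS} proved that the semistable $\cg$--torsors have a coarse moduli space $M_X(\cg)$, whose points are the $S$--equivalence classes. It is an irreducible normal projective variety of dimension
\begin{equation}\label{dim}
(g-1)\dim G+\tfrac12\sum_{i=1}^m\dim_{\mathbb R}\tau_i .
\end{equation}
It is homeomorphic to $R^\btau(\pi,K_G)/K_G$, and the stable torsors correspond to the irreducible homomorphisms. Later work treats real weights \cite{BBP}, the correspondence for general groups and with Higgs fields \cite{BGM}, and proper moduli spaces for group schemes which are not generically split \cite{AHH}.

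These results say nothing about the birational type. The moduli spaces of principal bundles under simply connected groups are unirational \cite{KNR}. Rationality is known for vector bundles of coprime rank and degree with fixed determinant \cite{KS}, for many spaces of parabolic bundles \cite{BY}, and for certain symplectic bundles \cite{BH}. For $PGL_n$--bundles the unramified Brauer group vanishes \cite{BHH}, so the classical obstruction to rationality is absent.

The purpose of this paper is to remove the hypothesis of simple connectedness from the theorem of Balaji and Seshadri, and to decide whether ``rational'' can be added to the resulting statement. It cannot, even for $SO_3$. To state the result we need one more term.

\begin{defe}\label{quat}
The group $G$ is {\em quaternionic} if it has a quotient $H=PGL_n$ or $H=PSp_n$, with $n\equiv2\pmod4$, such that some element of order two in $\mu$ maps to $-1\in\wt H\subset SL_n$. A weight $\theta_i$ is then called {\em odd} if the image of $\tau_i$ in $SL_n$ has an eigenvalue of odd multiplicity.
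\end{defe}

Examples are $SO_3$, $SO_4$, $PGL_{4k+2}$, $PSp_{4k+2}$, $SL_{4k+2}/\mu_2$, and their products with any semisimple group.

Recall that a variety is {\em retract rational} if the identity map of some dense open subset factors through an open subset of a projective space. Rational and stably rational varieties have this property.

\begin{theorem}\label{main}
Let $G$ be any connected semisimple group.
\begin{enumerate}
\item The semistable $\cg$--torsors have a coarse moduli space $M_X(\cg)$. It is a disjoint union of irreducible normal projective varieties $M^d_X(\cg)$, $d\in H^2(X,\mu)$, of dimension \eqref{dim}. There is a homeomorphism
\[
R^\btau(\pi,K_G)/K_G\simeq M_X(\cg),
\]
under which irreducible homomorphisms correspond to stable torsors.
\item Each $M_X^d(\cg)$ is unirational.
\item Let $G$ be quaternionic and let $X$ be very general of genus $g\geq5$. Then $M^d_X(\cg)$ is not retract rational, for every choice of $\cR$, $\bth$ and $d$. The same holds for $g=4$ if at least one weight is odd.
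\item For every curve $X$ of genus $g\geq 2$ and every prime $p$, there is a group $G=(SL_p)^k/\mu$ such that, for $\cR=\emptyset$, the unramified Brauer group of $M^0_X(\cg)$ has an element of order $p$. In particular this variety is not retract rational.
\end{enumerate}
\end{theorem}

Some comments on the statement and the proof follow.

\begin{rema}\hfill
\begin{enumerate}
\item ({\em What is new}) Parts (1) and (2) are deduced from \cite{BS} and \cite{He} by arguments familiar from the case without weights \cite{BLS,KNR}. The substance lies in (3) and (4). We know of no earlier example in which a component of the moduli space of bundles on a complex curve, with semisimple structure group, fails to be stably rational.

\item ({\em Rank two}) Let $SU_X(2,L)$ be the moduli space of rank two bundles with determinant $L$, and $J[2]$ the group of $2$--torsion line bundles. Part (3) says that $SU_X(2,L)/J[2]$ is not stably rational for very general $X$ of genus at least $5$. For $\deg L$ odd, $SU_X(2,L)$ itself is rational.

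\item ({\em The method}) We let $X$ degenerate to a curve whose dual graph is trivalent and non-planar. The graph defines a Galois cohomology class of degree $2$ or $3$ on the moduli space. We do not show that this class is unramified. We show that it is constant on rational curves defined over henselian fields, which is enough.

The use of degeneration against stable rationality goes back to Voisin \cite{Vo} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Matroids attached to degenerations are used in a different way in \cite{EGS}. Our form on the graph is a version of van Kampen's obstruction to planarity \cite{vK}. The class it gives for $K_{3,3}$ is of the kind found by Saltman \cite{Sa}; compare \cite{CTO}. Part (4) uses the method of Saltman and Bogomolov \cite{Sa,Bo}.

\item ({\em What is not proved}) We do not decide whether $M_X(\cg)$ can fail to be stably rational when $G$ is simply connected. For quaternionic groups we leave open the genera $2$ and $3$, and genus $4$ without an odd weight.
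\end{enumerate}
\end{rema}

\section{Parahoric torsors for semisimple groups}

\subsection{Passage to the simply connected cover}\label{cover}
Let $\wt\cg$ be the parahoric group scheme of $\wt G$ with the weights $\bth$. The group $\mu$ lies in the maximal torus of $\wt G$, so it is a closed central subgroup scheme of $\wt\cg$. Comparison of the big cells gives $\cg=\wt\cg/\mu$. A $\cg$--torsor $E$ on $X\times S$ therefore has a class
\[
w(E)\in H^2(X\times S,\mu),
\]
the obstruction to lifting it to $\wt\cg$. Let $\Bun^d(\cg)$ be the stack of torsors whose class on the geometric fibres is $d\in H^2(X,\mu)$. Semistability, stability and $S$--equivalence are defined as in \cite{BS}, by means of reductions of the generic fibre to parabolic subgroups and their parabolic degrees.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix $x_0\notin\cR$. For $\lambda\in Y(T)$, let $E_\lambda$ be the $\cg$--torsor induced from $\co(x_0)$ by $\lambda$. Choose $\lambda$ with $w(E_\lambda)=d$. The twist $\wt\cg^\lambda$ of $\wt\cg$ by $E_\lambda$ is the parahoric group scheme of $\wt G$ with the weights $\bth$ and one further weight $\pm\lambda$ at $x_0$. The conjugacy class of this weight is a single element $\zeta\in\mu$, and $d\mapsto\zeta$ is a bijection.

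Extension of the structure group, followed by twisting with $E_\lambda$, gives a morphism
\[
\Bun(\wt\cg^\lambda)\longrightarrow\Bun^d(\cg).
\]
The obstruction to lifting a family $E$ along it is $w(E)-w(E_\lambda)$. By proper base change it vanishes \'etale locally on $S$. Two lifts differ by a $\mu$--torsor, hence locally on $S$ by an element of the finite group $A=H^1(X,\mu)$. A torsor and its lift have the same parabolic reductions, with the same parabolic degrees. So they are semistable, or stable, together, and the $S$--equivalence classes of $\cg$--torsors of class $d$ are the $A$--orbits in $M_X(\wt\cg^\lambda)$. It follows that
\begin{equation}\label{quot}
M_X^d(\cg):=M_X(\wt\cg^\lambda)/A
\end{equation}
is the required coarse moduli space. By \cite{BS} it is irreducible, normal and projective, of dimension \eqref{dim}.

Also by \cite{BS}, $M_X(\wt\cg^\lambda)$ is homeomorphic to the space of conjugacy classes of tuples $(a_j,b_j,c_i)$ in $K_{\wt G}$ such that
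\begin{equation}\label{rel}
c_i\in\tau_i,\qquad \prod[a_j,b_j]\prod c_i=\zeta^{-1}.
\end{equation}
The group $A\simeq\mu^{2g}$ acts by multiplying the $a_j$ and $b_j$. Dividing by $A$ and letting $\zeta$ run through $\mu$, we obtain $R^\btau(\pi,K_G)/K_G$. Irreducibility is unaffected by the isogeny.
\end{proof}

\subsection{Hecke modifications and universal families}
We use two results of Heinloth \cite{He} on a parahoric group scheme with simply connected generic fibre, over an algebraically closed field. Its stack of torsors is smooth and connected, and every torsor is trivial on the complement of any point. In particular $\Bun^d(\cg)$ is irreducible. Moreover, taking $x_0=y$ in \S\ref{cover}, we see that over an algebraically closed field every $\cg$--torsor is trivial outside any given point $y\notin\cR$.

\begin{lema}\label{hecke}
Let $L\supset\bc$ be a field, let $y\in X(\bc)-\cR$, and let $E$ be a $\cg$--torsor on $X_L$ whose fibre at $y$ is trivial. For every $d$ there is a dominant morphism ${\mathbb A}^N_L\to\Bun^d(\cg)_L$, given by a family which is isomorphic over $X-y$ to the constant family $E$.
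\end{lema}

\begin{proof}
By smoothness $E$ is trivial on the formal disc at $y$. Regluing there defines a morphism from the affine Grassmannian of $G_L$ to $\Bun(\cg)_L$. By the preceding paragraph it is surjective on points with values in any algebraically closed field. The Grassmannian is the union of its Schubert cells, which are affine spaces over $L$. One of them contains a point lying over the generic point of $\Bun^d(\cg)_L$.
\end{proof}

Taking $L=\bc$ and $E$ trivial proves Theorem \ref{main}(2).

\begin{lema}\label{univ}
Suppose that $G$ is simple and adjoint. Then the map from the stack of semistable torsors to $M^d_X(\cg)$ is an isomorphism over a dense open subset.
\end{lema}

\begin{proof}
The tuples \eqref{rel} which act irreducibly on ${\rm Lie}\,G$ form an open set. It is non-empty: let $a_1,b_1$ generate a dense subgroup, and solve \eqref{rel} for $a_2,b_2$, using the fact that every element of $K_{\wt G}$ is a commutator (cf.\ \cite[\S8]{BS}).

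The torsor of such a tuple is stable. An automorphism of it gives an invariant holomorphic endomorphism of the adjoint bundle on a finite Galois cover of $X$. That bundle is unitary and flat, so the endomorphism is flat, hence a scalar. Since it preserves the bracket, it is the identity.

Thus the constructible locus of stable torsors without automorphisms is dense. It contains an open substack which is a variety. This variety maps injectively and dominantly to $M_X^d(\cg)$, hence birationally. The lemma follows, because a stable torsor is alone in its $S$--equivalence class.
\end{proof}

\section{Reduction graphs and quaternion algebras}

The aim of this section is to construct the torsor which will fail to be joined to the trivial one by a rational curve.

\subsection{Some preliminaries on Galois cohomology}\label{gal}
All fields in this section have characteristic different from $2$ and contain $\sqrt{-1}$. We write $H^*(L)$ for $H^*(L,\bz/2)$, and use the same notation for the \'etale cohomology of schemes. Thus $H^1(L)=L^*/L^{*2}$ and $H^2(L)=\Br(L)[2]$. Cup products are written as products. We have $(a)(a)=0$ and $(a)(1-a)=0$.

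We shall use the following known facts.
\begin{enumerate}
\item[(a)] Let $L$ be a henselian valued field, with residue field $F$ and value group $\Lambda$. Then $H^*(L)$ is the exterior algebra over $H^*(F)$ on the classes of any elements whose values form a basis of $\Lambda/2\Lambda$ \cite{Wa}.
\item[(b)] A class in $H^r(L(s))$ whose residues at all closed points of ${\mathbb A}^1_L$ vanish comes from $H^r(L)$ \cite[Part I, \S9]{GMS}.
\item[(c)] If $C$ is the conic of a quaternion algebra $Q$ over $L$, then the kernel of $\Br(L)\to\Br(L(C))$ is generated by $Q$ (Witt's theorem).
\item[(d)] Let $\mathcal Y$ be a normal projective flat curve over a complete discrete valuation ring. The index of a central simple algebra over its function field is the least common multiple of its indices over the fields ${\rm Frac}\,\widehat\co_{\mathcal Y,P}$. Here $P$ runs through all points of the special fibre, closed or not (\cite[Theorem 5.1]{HHK1}, \cite[\S9]{HHK2}).
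\end{enumerate}

\subsection{Double covers and cycles}\label{setup}
Let $k_0$ be a complete discretely valued field of characteristic $0$, whose residue field $\kappa$ is algebraically closed of characteristic $\neq2$. Let $k$ be its algebraic closure. In this section and the next, $X$ is a curve of genus $g$ over $k$ with {\em trivalent reduction}. By this we mean that all components of its stable reduction are rational and that the dual graph is trivalent.

Enlarge $k_0$ so that $X$ is defined over it and every class of $H^1(X)$ is represented by a function in $k_0(X)$ with even divisor. Enlarging it further, we get a regular projective model $\cx$ whose special fibre is a reduced normal crossing union of projective lines $X_v$. Its dual graph $\Delta$ is a subdivision of the trivalent graph. Let $t$ be a uniformizer of $k_0$.

At each vertex $v$ we name two of the edges $e_1=e_1(v)$ and $e_2=e_2(v)$. We choose $z_v\in k_0(X)$ restricting to a coordinate on $X_v$ for which these two nodes are $0$ and $1$, and the third node, if there is one, is $\infty$.

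A {\em flow} with values in an $\ff_2$--vector space $V$ is a family $(\xi_e)$ in $V$, indexed by the edges, whose sum at each vertex is zero. The flows form the space $Z\otimes V$, where $Z=H_1(\Delta,\ff_2)$ has dimension $g$. Since the valences are at most $3$, every element of $Z$ is a union of pairwise disjoint circuits. Throughout, ``disjoint'' means having no common vertex.

\begin{lema}\label{cycle}
There is a linear surjection $u:H^1(X)\to Z$ with the following property. Let $f$ represent $\alpha$, and put $u=u(\alpha)$. Then in ${\rm Frac}\,\widehat\co_{\cx,P}$, up to squares and powers of $t$, the function $f$ equals
\begin{enumerate}
\item $z_v^{u_{e_1}}(1-z_v)^{u_{e_2}}$, if $P$ is the generic point of $X_v$;
\item $x^{u_e}$, if $P$ is the node $e$, with equation $xy=t$;
\item $1$, if $P$ is any other closed point.
\end{enumerate}
\end{lema}

\begin{proof}
Write ${\rm div}(f)=2D+\sum n_vX_v$ on $\cx$, with $D$ horizontal. For an edge $e$ joining $v$ and $v'$, put $u_e=n_v+n_{v'}\bmod2$. At a closed point $D$ is principal and the units of $\widehat\co_{\cx,P}$ are squares. This gives (2) and (3). The restriction of $f/t^{n_v}$ to $X_v$ has order congruent to $u_e$ at the node $e$, and even order elsewhere. So $u$ is a flow, and Hensel's lemma gives (1).

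If $u=0$, then $f$ or $tf$ has even divisor on $\cx$. In that case $\alpha$ comes from $H^1(\cx)=H^1(\cx_\kappa)$, which has dimension $g$. Since $H^1(X)$ has dimension $2g$, the map $u$ is onto.
\end{proof}

\begin{lema}\label{edge}
Let $K$ be a henselian valued extension of $k$, and let $e$ be an edge. There is a field $K_e\supset K(X)$, with an element $z$, such that
\[
H^*(K_e)=H^*(K)\oplus H^*(K)\cdot(z),
\]
and such that each $\alpha\in H^1(X)$ maps to $u(\alpha)_e\,(z)$ in $H^1(K_e)$.
\end{lema}

\begin{proof}
Let $F$ and $\Lambda$ be the residue field and value group of $K$, and let $v$ be an end of $e$. The component $X_v$ defines a Gauss valuation of $K(X)$, with value group $\Lambda$ and residue field $F(z_v)$. Compose it with the valuation of $F(z_v)$ at the node $e$, and let $K_e$ be the henselization. Let $z\in k_0(X)$ lift a parameter of $X_v$ at the node. The residue field of $K_e$ is $F$. Its value group is the direct sum of $\Lambda$ and the infinite cyclic group generated by the value of $z$. So the first assertion follows from \S\ref{gal}(a).

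The restriction of $f/t^{n_v}$ to $X_v$ has order congruent to $u(\alpha)_e$ at the node, and its leading coefficient lies in $\kappa$. As $t$ is a square in $k$, the second assertion follows from Hensel's lemma.
\end{proof}

\begin{defe}
A flow $\xi$ with values in $H^1(F)$ is {\em tight} if $\xi_{e_1}\xi_{e_2}=0$ in $H^2(F)$ at every vertex.
\end{defe}

Given a field $F\supset\kappa$, choose a complete discretely valued field $K_0\supset k_0$ with uniformizer $t$ and residue field $F$. Put $K_F=K_0\otimes_{k_0}k$. This is a henselian field with residue field $F$ and divisible value group. Hence $H^*(K_F)=H^*(F)$.

\begin{propo}\label{index}
Let $\xi$ be a tight flow with values in $H^1(F)$, and put $K=K_F$. There is a $PGL_2$--torsor on $X_K$ which is trivial at every point of $X(k)$, and whose Brauer class in $H^2(K_e)$ is $\xi_e\,(z)$ for every edge $e$.
\end{propo}

\begin{proof}
By Lemma \ref{cycle} we may write $\xi=\sum u(\alpha_j)\otimes\eta_j$, with $\alpha_j\in H^1(X)$ and $\eta_j\in H^1(F)$. Put
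\[
Q=\sum\alpha_j\eta_j\in\Br(X_K).
\]
This class vanishes at the points of $X(k)$, and has the stated images in the fields $K_e$. It suffices to show that its index over $K(X)$ is at most $2$. For then a maximal order in the corresponding algebra of degree $2$ is an Azumaya algebra on $X_K$.

Represent the $\eta_j$ by units of $K_0$. Then $Q$ is defined over $K_0(\sqrt t)$. Apply \S\ref{gal}(d) to the base change of $\cx$ to the valuation ring of this field, which is normal. Each of its completed local rings contains one of those of $\cx$. By Lemma \ref{cycle}, the image of $Q$ in the fraction field is therefore $0$, or $\xi_e\,(x)$, or
\[
\xi_{e_1}(z_v)+\xi_{e_2}(1-z_v)=\bigl(\xi_{e_1}+(1-z_v)\bigr)\bigl(\xi_{e_2}+(z_v)\bigr).
\]
The last equality uses tightness. In each case we get the class of a quaternion algebra.
\end{proof}

\subsection{Non-planar graphs}
A flow $\xi$ with values in $H^1(L)$ is a linear map $Z^*\to H^1(L)$. It extends to a ring homomorphism $\bigwedge Z^*\to H^*(L)$, which we write as $\beta\mapsto\beta(\xi)$. We regard $\beta\in\bigwedge^rZ^*$ as an alternating $r$--form on $Z$. For any expression $\xi=\sum u_i\otimes\eta_i$ we then have
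\begin{equation}\label{expand}
\beta(\xi)=\sum_{i_1<\dots<i_r}\beta(u_{i_1},\dots,u_{i_r})\,\eta_{i_1}\cdots\eta_{i_r}.
\end{equation}
An edge $e$ is regarded as the linear form $u\mapsto u_e$.

\begin{defe}
An alternating $r$--form on $Z$ is {\em admissible} if it vanishes on every $r$--tuple of pairwise disjoint circuits.
\end{defe}

\begin{propo}\label{kur}
Suppose that $\Delta$ contains a subdivision $\Delta'$ of $K_{3,3}$.
\begin{enumerate}
\item There are an admissible $2$--form $\beta$, a field $F\supset\kappa$, and a tight flow $\xi$ with values in $H^1(F)$, such that $\beta(\xi)\neq0$.
\item If $\Delta$ also contains a circuit disjoint from $\Delta'$, the same holds with an admissible $3$--form.
\end{enumerate}
\end{propo}

\begin{proof}
(1) Consider the bilinear form on $Z$ given by
\[
\omega=\sum_e e\otimes e+\sum_v\,(e_1\otimes e_1+e_2\otimes e_2+e_1\otimes e_2).
\]
The value $\omega(u,u)$ is the number of edges of $u$ plus the number of its vertices, which is even. So $\omega$ is alternating. It is clearly admissible.

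Let $p_1,p_2,p_3$ and $q_1,q_2,q_3$ be the branch vertices of $\Delta'$, and $[ab]$ its path from $p_a$ to $q_b$. For $i,j\in\{1,2\}$, let $C_{ij}$ be the circuit through $p_i,q_j,p_3,q_3$. For a bilinear form $\gamma$ on $Z$, put
\[
\Phi(\gamma)=\gamma(C_{11},C_{22})+\gamma(C_{12},C_{21}).
\]
If $e$ or $e'$ lies outside $\Delta'$, then $\Phi(e\otimes e')=0$. If $e$ lies on $[ab]$ and $e'$ on $[a'b']$, direct evaluation gives
\[
\Phi(e\otimes e')=1\iff a\neq2,\quad a'\neq1,\quad b\neq b'.
\]
So, for edges with a common vertex, $\Phi(e\otimes e')=1$ exactly when $e$ and $e'$ are distinct edges at $p_3$. Consequently
\begin{equation}\label{phi}
\Phi(\omega)=1,\qquad\Phi(e_1\wedge e_2)=0\ \text{ at every vertex.}
\end{equation}

Let $F_0=\kappa(s_{11},s_{12},s_{21},s_{22})$ be a rational function field, and put $\xi=\sum C_{ij}\otimes(s_{ij})$. Let $F$ be the function field of the product of the conics of the quaternion classes $\xi_{e_1}\xi_{e_2}$, taken over all vertices. Then $\xi$ is tight over $F$. By \S\ref{gal}(c), applied to one conic at a time, these classes generate the kernel of $H^2(F_0)\to H^2(F)$.

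The six products of pairs of distinct classes $(s_{ij})$ are linearly independent in $H^2(F_0)$, as one sees in an iterated Laurent series field. On their span, consider the sum of the coefficients of $(s_{11})(s_{22})$ and $(s_{12})(s_{21})$. By \eqref{expand}, this functional takes $\gamma(\xi)$ to $\Phi(\gamma)$ for every alternating $\gamma$. By \eqref{phi}, it vanishes on the kernel above but not on $\omega(\xi)$. Hence $\omega(\xi)\neq0$ in $H^2(F)$, and we take $\beta=\omega$.

(2) Let $C$ be the further circuit and $e$ one of its edges. The form $\beta=\omega\wedge e$ is admissible because $\omega$ is. Over $F(s)$, with $s$ an indeterminate, the flow $\xi^+=\xi+C\otimes(s)$ is tight, since $C$ is disjoint from $\Delta'$. We have
\[
\beta(\xi^+)=\omega(\xi^+)\,(s)=\omega(\xi)\,(s).
\]
The residue of this class at $s=0$ is $\omega(\xi)\neq0$.
\end{proof}

\section{Rational curves of parahoric torsors}

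\subsection{The flow of a torsor}\label{flow}
We keep the notation of \S\ref{setup}. Let $H$ be $PGL_n$ or $PSp_n$, with $n\equiv2\pmod4$, and let $\cH$ be a parahoric group scheme for $H$ on $X$. The $2$--primary part of the centre of $\wt H$ is $\{\pm1\}$. So an $\cH$--torsor $E$ on $X\times_kS$ has a class in
\[
H^2(X\times_kS)=H^2(S)\,\oplus\,\bigl(H^1(X)\otimes H^1(S)\bigr)\,\oplus\,\bigl(H^2(X)\otimes H^0(S)\bigr),
\]
namely the $2$--primary part of $w(E)$. Fix a basis $\alpha_j$ of $H^1(X)$, and write the first two components as $Q_0$ and $\sum\alpha_j\otimes\eta_j$.

\begin{defe}
The {\em flow of $E$} is $\xi(E)=\sum u(\alpha_j)\otimes\eta_j\in Z\otimes H^1(S)$.
\end{defe}

Its formation commutes with base change. For $S={\rm Spec}\,L$, the third component vanishes at the generic point of $X_L$. Hence
\begin{equation}\label{Q}
Q(E):=Q_0+\sum\alpha_j\eta_j\in H^2(L(X))
\end{equation}
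is the $2$--primary part of the class of the central simple algebra of degree $n$ defined by $E$. Since $4\nmid n$, {\em it is the class of a quaternion algebra}.

If $L=K$ is a henselian valued extension of $k$, the image of $Q(E)$ in $H^2(K_e)$ is $Q_0+\xi(E)_e\,(z)$. By Lemma \ref{edge}, the flow then depends only on the generic fibre of $E$.

\begin{lema}\label{odd}
If some weight of $\cH$ is odd, then $Q_0=0$ for every torsor on $X_L$ and every field $L\supset k$.
\end{lema}

\begin{proof}
Let $\theta_i$ be odd. The class $Q_0$ is the $2$--primary part of the obstruction to lifting the fibre $E_{x_i}$ to $\wt\cH_{x_i}$. The reductive quotient of this group is the centralizer of $\exp(2\pi\sqrt{-1}\,\theta_i)$ in $\wt H$. The determinant on an eigenspace of odd dimension is therefore a character of $\wt\cH_{x_i}$ which is non-trivial on $-1$. A character of the whole group sends the obstruction to zero in $\Br(L)$. Thus an odd multiple of $Q_0$ vanishes.
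\end{proof}

\subsection{Constancy along rational curves}

\begin{theorem}\label{const}
Let $\beta$ be an admissible $r$--form. Assume that $r=3$, or that $r=2$ and some weight is odd. Let $K$ be a henselian valued extension of $k$, let $W\subset\bp^1_K$ be open, and let $E$ be an $\cH$--torsor on $X\times_kW$. Then the class $\beta(\xi(E_a))\in H^r(K)$ does not depend on $a\in W(K)$.
\end{theorem}

\begin{proof}
Let $\xi$ be the flow of $E$ over the function field $K(s)$ of $W$. By \S\ref{gal}(b), it suffices to show that $\beta(\xi)$ has no residue at any closed point of the line. Fix such a point, with uniformizer $\varpi\in K(s)$ and residue field $K'$. The field $K'$ is finite over $K$, so it is again henselian. Over the completion at this point, write
\[
Q_0=Q_0'+\delta\,(\varpi),\qquad \eta_j=\eta_j'+\epsilon_j(\varpi),
\]
with $Q'_0\in H^2(K')$, with $\delta,\eta'_j\in H^1(K')$, and with $\epsilon_j\in\ff_2$. Put
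\[
\alpha=\sum\epsilon_j\alpha_j,\qquad u=u(\alpha),\qquad\xi'=\sum u(\alpha_j)\otimes\eta'_j .
\]
Then $\xi=\xi'+u\otimes(\varpi)$. By \eqref{expand}, the residue of $\beta(\xi)$ is $\beta_u(\xi')$, where $\beta_u$ is the contraction of $\beta$ with $u$. We may assume $u\neq0$.

\smallskip
{\em Step 1.} The point defines a discrete valuation of $K(X)(s)$, with residue field $K'(X)$. Over the completion, \eqref{Q} becomes
\[
Q(E)=Q'+(\delta+\alpha)(\varpi),\qquad Q'=Q_0'+\sum\alpha_j\eta'_j .
\]
Here $\delta+\alpha\neq0$, since $\alpha$ stays non-zero over $\overline{K'}(X)$. A quaternion class with non-zero residue has the form $(a)(\varpi b)$ with units $a$ and $b$. Therefore
\begin{equation}\label{div}
Q'=(\delta+\alpha)(\bar b)\quad\text{in }H^2(K'(X)),\quad\text{for some }\bar b\in K'(X)^*.
\end{equation}

\smallskip
{\em Step 2.} We read \eqref{div} in the field $K'_e$ of Lemma \ref{edge}. There $(\bar b)=\nu_e+\epsilon_e(z)$, with $\nu_e\in H^1(K')$ and $\epsilon_e\in\ff_2$. Thus
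\[
Q_0'+\xi'_e\,(z)=\bigl(\delta+u_e(z)\bigr)\bigl(\nu_e+\epsilon_e(z)\bigr).
\]
Comparing coefficients, we get for every edge $e$
\begin{equation}\label{coef}
Q'_0=\delta\nu_e,\qquad\xi'_e=u_e\nu_e+\epsilon_e\delta .
\end{equation}

Write $u=C_1+\dots+C_l$ as a union of disjoint circuits. By \eqref{coef}, the flow $\xi'$ taken modulo $\delta$ is supported on $u$. It is therefore constant on each $C_i$. Hence
\[
\xi'=\sum_iC_i\otimes\lambda_i+u'\otimes\delta
\]
for some $\lambda_i\in H^1(K')$ and $u'\in Z$. Taking an edge $e$ of $C_i$ and using \eqref{coef} again, we find
\begin{equation}\label{same}
\lambda_i\delta=\xi'_e\delta=\nu_e\delta=Q'_0\qquad\text{for every }i.
\end{equation}

\smallskip
{\em Step 3.} Suppose $r=3$. By \eqref{expand},
\[
\beta_u(\xi')=\sum_{i<j}\beta(u,C_i,C_j)\,\lambda_i\lambda_j+\sum_i\beta(u,C_i,u')\,\lambda_i\delta .
\]
The first sum vanishes because $\beta$ is alternating and admissible. By \eqref{same}, the second sum is $\beta(u,u,u')\,Q_0'=0$.

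Suppose $r=2$. Then $\delta=0$ by Lemma \ref{odd}, and $\beta_u(\xi')=\sum_i\beta(u,C_i)\lambda_i=0$.
\end{proof}

\section{The birational type of the moduli space and the main theorem}

\subsection{Quaternionic groups}

\begin{lema}\label{sl2}
If $\zeta\in\wt G$ is central of order two, there is a homomorphism $SL_2\to\wt G$ taking $-1$ to $\zeta$.
\end{lema}

\begin{proof}
As $\wt G$ is simply connected, $\zeta=\prod_{\gamma\in I}\gamma^\vee(-1)$ for some set $I$ of simple roots. Since $\zeta$ is central, $\sum_{\gamma\in I}(\gamma^\vee,\gamma')$ is even for every simple root $\gamma'$.

Suppose that the subdiagram $I$ had a component with more than one vertex. That component would have an end $\gamma'$ whose only neighbour $\gamma$ in $I$ satisfies $(\gamma^\vee,\gamma')=-1$. The sum would then be odd. So the roots in $I$ are pairwise non-adjacent, and their subgroups $SL_2$ commute. Take the diagonal homomorphism into their product.
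\end{proof}

\begin{theorem}\label{irr}
Let $G$ be quaternionic. Suppose that there is a field isomorphism $\bc\simeq k$, with $k$ as in \S\ref{setup}, under which $X$ has trivalent reduction and the dual graph contains a subdivision of $K_{3,3}$. Suppose further that the graph has a circuit disjoint from this subdivision, or that some weight is odd. Then no $M^d_X(\cg)$ is retract rational.
\end{theorem}

\begin{proof}
Identify $\bc$ with $k$. Let $H$ be the quotient in Definition \ref{quat}, and $\cH$ its parahoric group scheme for the induced weights. By the flow of a $\cg$--torsor we mean that of the induced $\cH$--torsor. Take $\beta$, $F$ and $\xi$ from Proposition \ref{kur}, using part (2) if there is a disjoint circuit and part (1) otherwise. Put $K=K_F$.

We define two $\cg$--torsors on $X_K$. Let $E_0$ be the trivial one. Lemma \ref{sl2} gives a homomorphism $PGL_2\to G$ whose composite with $G\to H$ lifts to a homomorphism $SL_2\to\wt H$ taking $-1$ to $-1$. Induce a $G$--torsor from the $PGL_2$--torsor of Proposition \ref{index}. It is trivial on the formal discs at the points of $\cR$. So its restriction to $X_K-\cR$ extends to a $\cg$--torsor $E_1$.

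The class $Q(E_1)$ is the Brauer class of the $PGL_2$--torsor. By \S\ref{flow}, every torsor on $X_K$ with the generic fibre of $E_1$ has flow $\xi$. Likewise every torsor with the generic fibre of $E_0$ has flow $0$. By Lemma \ref{hecke}, the semistable torsors of each of these two kinds give a Zariski dense set of $K$--points of $M=M^d_X(\cg)$.

Since $\wt H$ is a direct factor of $\wt G$, formula \eqref{quot} shows that $M$ maps onto a component of $M_X(\cH)$. By Lemma \ref{univ}, there is then a dense open set $U\subset M$ and an $\cH$--torsor $\mathcal E$ on $X\times U$ with the following property. At a $K$--point of $U$ represented by a $\cg$--torsor $E$, the fibre of $\mathcal E$ is the torsor induced by $E$.

Suppose that $M$ is retract rational. After shrinking $U$, its identity map factors as $U\to V\to U$ with $V$ open in some $\bp^N$. Choose points $a_0,a_1\in U(K)$ of the two kinds. Let $W$ be the intersection of $V_K$ with the line through their images. The morphism $W\to U$ takes two $K$--points of $W$ to $a_0$ and $a_1$. Theorem \ref{const}, applied to the pull-back of $\mathcal E$, gives $\beta(\xi)=\beta(0)=0$ in $H^*(K)=H^*(F)$. This contradicts Proposition \ref{kur}.
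\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Start from $K_{3,3}$, whose first Betti number is $4$. Perform the following operation $g-4$ times: subdivide an edge of the $K_{3,3}$, and join the new vertex to a further vertex carrying a loop. The result is a trivalent graph with first Betti number $g$. It contains a subdivision of $K_{3,3}$ and, if $g\geq5$, a circuit disjoint from it.

This graph is the dual graph of a stable curve over $\bq$, with a universal deformation over $\bq[[t_1,\dots,t_{3g-3}]]$. Map this ring to $\bc[[t]]$ by $t_i\mapsto c_it$, where the $c_i\in\bc$ are algebraically independent. The map is injective. So we get a curve over $k=\overline{\bc((t))}$ which has the given reduction and lies over the generic point of the moduli space $M_{g,\bq}$.

A very general complex curve also lies over this generic point. The fields $\bc$ and $k$ have the same transcendence degree over the countable field $\overline{\bq(M_g)}$. Hence some isomorphism $\bc\simeq k$ identifies the two curves, and Theorem \ref{irr} applies.
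\end{proof}

\begin{rema}
Theorem \ref{irr} also gives explicit examples. Let $p$ be an odd prime, and let $X\subset\bp^1\times\bp^1$ be the curve of bidegree $(3,3)$ with affine equation
\[
x(x+1)\,y(y+1)=p\,(x-1)^3(y-1)^3 .
\]
Modulo $p$ it is the union of three lines from each ruling, with dual graph $K_{3,3}$. The bihomogeneous form multiplying $p$ does not vanish at the nine nodes. So the model over $\bz_p$ is regular, and $X$ is smooth of genus $4$. Take for $k_0$ the completed maximal unramified extension of $\bq_p$. We conclude that the components of the moduli space of parabolic $PGL_2$--bundles on this complex curve, with a flag at one or more points, are not stably rational.
\end{rema}

\subsection{Examples on every curve}
Now let $X$ be any complex curve of genus $g\geq2$, and let $p$ be a prime. Let $N$ be the moduli space of semistable $SL_p$--bundles on $X$. The group $J[p]=H^1(X,\mu_p)$ acts on $N$. We identify $\mu_p$ with $\ff_p$, and denote the Weil pairing on $J[p]$ by $\langle\ ,\ \rangle$.

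The divisor class group of $N$ is infinite cyclic, generated by the theta bundle $\mathcal L$ \cite{DN}. The theta map identifies $|\mathcal L|^*$ with the linear system $|p\Theta|$ on the Jacobian, equivariantly for $J[p]$ \cite{BNR}. So the commutator pairing of the lifts of elements of $J[p]$ to $\mathcal L$ is the Weil pairing, up to sign. In particular $J[p]$ acts faithfully on $N$.

\begin{proof}[Proof of Theorem \ref{main}(4)]
Let $\mu$ be an $\ff_p$--vector space of dimension $4g+2$. On its dual $\mu^*$ consider the quadratic form
\[
q=\sum_{i=1}^{2g+1}x_iy_i .
\]
Let $\ell_1,\dots,\ell_k\in\mu^*$ be its non-zero isotropic vectors, and let $\ell_0$ be a vector with $q(\ell_0)\neq0$.

Any quadratic form which vanishes at $\ell_1,\dots,\ell_k$ is a multiple of $q$. Indeed, its vanishing at the basis vectors, and at the sums of two orthogonal basis vectors, leaves only the monomials $x_iy_i$. Its vanishing at the vectors with $x_1=y_1=x_j=-y_j=1$, and all other coordinates zero, makes their coefficients equal.

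Embed $\mu$ in $(\mu_p)^k$ by $\ell_1,\dots,\ell_k$, and put $G=(SL_p)^k/\mu$. By \eqref{quot},
\[
M=M_X^0(\cg)=N^k/A,\qquad A=\mu\otimes J[p],
\]
and $A$ acts faithfully. The group $H^2(A,\bc^*)$ is the group of alternating forms on $A$. For $\ell\in\mu^*$ put $b_\ell(a,a')=\langle\ell(a),\ell(a')\rangle$. We show that the image of $b_{\ell_0}$ in $\Br(\bc(M))$ is non-zero and unramified.

\smallskip
{\em The class is non-zero.} Consider the exact sequence of $A$--modules
\[
1\to\bc^*\to\bc(N^k)^*\to{\rm Div}(N^k)\to{\rm Cl}(N^k)\to0 .
\]
As $N$ is unirational, ${\rm Cl}(N^k)=\bz^k$. Also $H^1(A,{\rm Div}(N^k))=0$, since this is a permutation module. Therefore the kernel of
\[
H^2(A,\bc^*)\to H^2(A,\bc(N^k)^*)\subset\Br(\bc(M))
\]
is generated by the obstructions to linearizing the $k$ theta bundles, that is, by $b_{\ell_1},\dots,b_{\ell_k}$.

For $a,a'\in A$, the function $\ell\mapsto b_\ell(a,a')$ is a quadratic form on $\mu^*$. Every product of two linear forms arises in this way. A relation $b_{\ell_0}=\sum_{i\geq1}c_ib_{\ell_i}$ would thus give $q(\ell_0)=\sum c_iq(\ell_i)=0$, which is false.

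\smallskip
{\em The class is unramified.} Take a discrete valuation of $\bc(M)$ which is trivial on $\bc$. Let $D\subset A$ be its decomposition group, and let $a$ generate its inertia group. Write an alternating form $b$ on $D$ as a sum of products of characters, chosen from a basis in which at most one character is ramified. This shows that the residue of $b$ vanishes exactly when $b(a,a')=0$ for all $a'\in D$.

The forms $b_{\ell_i}$ with $i\geq1$ give the zero Brauer class, so they satisfy this condition. Thus for $a'\in D$, the quadratic form $\ell\mapsto b_\ell(a,a')$ is a multiple of $q$. But it is a sum of $2g$ products of linear forms, so its polar form has rank at most $4g$. The polar form of $q$ has rank $4g+2$. Hence the multiple is zero, and $b_{\ell_0}(a,a')=0$.

Finally, the unramified Brauer group of a retract rational complex variety is trivial \cite{Sa}.
\end{proof}

\end{document}
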